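# Absolutely minimizing vector-valued Lipschitz extensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every limit, as $p\to\infty$, of minimizers of $\int|Du|^p$ among maps from a domain in $\mathbb R^n$ to $\mathbb R^m$ is an absolute minimizer of $\|Du\|_{L^\infty}$. Here $|\cdot|$ is the operator norm; the Schatten $p$-norm may also be used in the integral. This gives vectorial absolute minimizers for all Lipschitz boundary data in all dimensions, with a dimension-free interior gradient bound. By a separate construction we answer the question of Naor and Sheffield whether Kirszbraun's theorem has an absolutely minimal version in arbitrary Hilbert spaces.

## 1. Introduction

Write $\operatorname{Lip}(u,A)$ for the Lipschitz constant of $u$ on $A$, and $\operatorname{lip}u(x)=\inf_{r>0}\operatorname{Lip}(u,B(x,r))$. For a matrix $A$, let $|A|_q$ be the $\ell^q$ norm of its singular values, and let $|A|=|A|_\infty$ be the operator norm.

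A Lipschitz map $u$ is *absolutely minimal* in an open set $\Omega$ if
$$\operatorname{Lip}(u,V)=\operatorname{Lip}(u,\partial V)\quad\text{for every open }V\subset\Omega. \tag{1}$$
Kirszbraun's theorem gives an extension of given boundary data that satisfies (1) for $V=\Omega$. The problem is to satisfy (1) for all $V$ at once.

### Previous results

For real-valued functions, existence is due to Aronsson [1] and uniqueness to Jensen [12]. The solution is the limit of $p$-harmonic functions [3], and existence extends to length spaces [13, 16]. Absolute minimizers of general supremal functionals are known to exist when the domain or the target is one-dimensional [2]. Beyond these cases, the best results I know are the following.

- Naor and Sheffield [18] treated tree-valued maps. They asked (Question 2) whether every Lipschitz map from a closed subset of a Hilbert space to a Hilbert space has an absolutely minimal extension.
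- Sheffield and Smart [20] solved a stronger ("tight") problem on finite graphs and characterized classes of smooth solutions. They expected minimizers of $\int|Du|^p$, with the operator norm, to converge to an optimal extension. They noted the difficulty that this norm is neither smooth nor strictly convex.
- Hirn and Le Gruyer [11] constructed quasi-absolutely minimal extensions on compact sets. These satisfy a version of (1) with an error, for unions of boundedly many balls with radii bounded below.
- Daskalopoulos and Uhlenbeck [7] showed that limits of minimizers of $\int|Du|_p^p$ minimize the *global* Lipschitz constant.
- Carano, Katzourakis and Moser [5] proved existence for a weaker notion, which allows only compactly supported variations. Both [5] and Moser [17] record the existence of vectorial absolute minimizers as open.

### New results

**Theorem 1.** *Let $\Omega\subset\mathbb R^n$ be bounded and open, and let $g:\mathbb R^n\to\mathbb R^m$ be Lipschitz. For each $p\ge2n$ choose $q=q(p)\in[p,\infty]$ and a minimizer $u_p$ of $\int_\Omega|Dv|_q^p$ in $g+W_0^{1,p}(\Omega;\mathbb R^m)$. The family $(u_p)$ is precompact in $C(\overline\Omega;\mathbb R^m)$. If $u_p\to u$ along a sequence $p\to\infty$, then $u$ is Lipschitz, $u=g$ on $\partial\Omega$, and the following hold.*

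*(a) The map $u$ is an absolute minimizer in Aronsson's sense: if $V\subset\Omega$ is open, and $v\in C(\overline V;\mathbb R^m)$ is locally Lipschitz in $V$ with $v=u$ on $\partial V$, then*
$$\|Du\|_{L^\infty(V)}\le\|Dv\|_{L^\infty(V)}.$$

*(b) The map $u$ satisfies (1).*

*(c) If $\overline B(x,r)\subset\Omega$, then $\operatorname{lip}u(x)\le \frac8r\sup_{B(x,r)}|u-u(x)|$.*

*(d) For compact $K\subset\Omega$, $\ \limsup\|Du_p\|_{L^p(K)}\le\max_K\operatorname{lip}u$.*

The choice $q=\infty$ is the approximation of Sheffield and Smart, and $q=p$ is that of Daskalopoulos and Uhlenbeck.

**Theorem 2.** *Let $H_1,H_2$ be real Hilbert spaces with $\dim H_2\ge2$, and let $Y\subset H_1$ be closed and nonempty. Every Lipschitz map $f:Y\to H_2$ has an extension to $H_1$, with the same Lipschitz constant, that is absolutely minimal in $H_1\setminus Y$.*

No separability or boundedness is assumed. Together with the classical real-valued case, this answers the question of Naor and Sheffield.

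I make no claim about uniqueness, about tightness in the sense of [20], or about the supremal functional of the Frobenius norm.

### Method

Theorem 1 builds on the idea used by Katzourakis [14] for PDE-constrained problems (see also [8]). One solves the $L^p$ problem, normalizes the weights in its optimality condition to measures of bounded mass, and passes to the limit in that condition.

Such measures see only the set where the global maximum is attained. We multiply them by $e^{p\Phi(x,u_p(x))}$, which makes them concentrate at other points. We then test with a simultaneous variation of domain and target. The result is a viscosity-type inequality on the graph of $u$ (Proposition 5), which replaces the comparison principle of the scalar theory.

Theorem 2 is proved independently, by folding thin strips. It does not select a canonical extension.

We use Kirszbraun's theorem freely: a Lipschitz map from a subset of a Hilbert space to a Hilbert space extends with the same constant. We also use *gluing*. If an $L$-Lipschitz map is replaced on the closures of disjoint open sets by $L$-Lipschitz maps with the same boundary values, it remains $L$-Lipschitz. To see this, cut a segment where it meets the relevant boundaries.

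## 2. The $L^p$ minimizers

Minimizers exist by convexity and coercivity. Extend $u_p$ by $g$ outside $\Omega$, and put
$$M=\operatorname{Lip}(g,\mathbb R^n),\qquad F(A)=|A|_q^p,\qquad f_p=F(Du_p).$$
Since $|A|\le|A|_q\le n^{1/p}|A|$, we have $\int_\Omega f_p\le n|\Omega|M^p$. By the Hölder and Morrey inequalities, $(u_p)$ is bounded in $C^{0,1/2}(\overline\Omega)$, hence precompact.

Fix a sequence $p\to\infty$ with $u_p\to u$ uniformly. Then $u$ is $M$-Lipschitz on $\mathbb R^n$ and equals $g$ outside $\Omega$. Pass to a subsequence along which $\omega(B)=\lim(\int_Bf_p)^{1/p}$ exists for every rational open ball $B\subset\Omega$. Define
$$\Lambda(x)=\inf\{\omega(B):x\in B\}.$$
This function is upper semicontinuous. Weak lower semicontinuity gives $\|Du\|_{L^r(B)}\le|B|^{1/r}\omega(B)$ for all finite $r>1$. Hence
$$\operatorname{lip}u\le\Lambda\le M.\tag{2}$$

Suppose continuous functions $\varphi_p$ converge uniformly to $\varphi$. For compact $K\subset\Omega$ and open $O\subset\Omega$, covering by small rational balls gives
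$$\limsup\Big(\int_Ke^{p\varphi_p}f_p\Big)^{1/p}\le\max_K e^\varphi\Lambda,\qquad
\liminf\Big(\int_Oe^{p\varphi_p}f_p\Big)^{1/p}\ge\sup_O e^\varphi\Lambda.\tag{3}$$

We need higher integrability with a constant polynomial in $p$. For $q=p$ and $n=2$, a stronger estimate is in [7]. The following proof uses localized translations, as in Savaré [19], and needs no smoothness of the norm.

**Lemma 3.** *Let $\gamma=2n/(2n-1)$. For concentric balls $B_r\subset B_{6r}\subset\Omega$,*
$$\Big(r^{-n}\int_{B_r}f_p^\gamma\Big)^{1/\gamma}\le C(n)\,p\,r^{-n}\int_{B_{6r}}f_p .$$

*Proof.* Rescale so that $r=1/2$, and put $\mathcal E=\int_{B_3}f_p$. For $|h|<1$, both $v_1=u_p$ and $v_2=u_p(\cdot+h)$ are minimizers on $B_2$, and $\|v_2-v_1\|_{L^p(B_2)}\le|h|\mathcal E^{1/p}$.

Take a 1-Lipschitz function $0\le\eta\le1$ that equals $1$ on $B_1$ and $0$ outside $B_2$. Set
$$A_1=Dv_1+\tfrac\eta2(Dv_2-Dv_1),\qquad A_2=Dv_2-\tfrac\eta2(Dv_2-Dv_1),$$
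$$I=\int_{B_2}\big(F(Dv_1)+F(Dv_2)\big)\le2\mathcal E,\qquad J=\int_{B_2}\big(F(A_1)+F(A_2)\big).$$
Use convexity of $F$ on $B_2\setminus B_1$ and convexity of $\sqrt F$ on $B_1$. This gives
$$I-J\ge\tfrac12\int_{B_1}\big(\sqrt{F(Dv_2)}-\sqrt{F(Dv_1)}\big)^2 .$$

Now compare $v_1$ with $v_1+\frac\eta2(v_2-v_1)$, and $v_2$ with $v_2-\frac\eta2(v_2-v_1)$. Minimality and Minkowski's inequality give
$$I^{1/p}\le J^{1/p}+\tfrac12|h|(2\mathcal E)^{1/p}.$$
Thus $I-J\le pI^{1-1/p}(I^{1/p}-J^{1/p})\le p|h|\mathcal E$, and so
$$\int_{B_1}\big|\sqrt{f_p(x+h)}-\sqrt{f_p(x)}\big|^2dx\le2p|h|\mathcal E .$$
Integrating against $|h|^{-n-1/2}dh$ over $|h|<1$ gives $\|\sqrt{f_p}\|^2_{W^{1/4,2}(B_{1/2})}\le Cp\mathcal E$. The fractional Sobolev embedding $W^{1/4,2}(B_{1/2})\subset L^{2\gamma}(B_{1/2})$ finishes the proof. ∎

Let $F'(A;H)$ be the one-sided directional derivative of the convex function $F$. We have $F'(0;H)=0$. For $A\ne0$,
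$$F'(A;H)=pF(A)\sum_i\theta_i\frac{\langle He_i,Ae_i\rangle}{\lambda_i^2}.\tag{4}$$
Here the $e_i$ are some orthonormal eigenvectors of $A^TA$, $\lambda_i=|Ae_i|$, and
$$\theta_i>0,\qquad\sum_i\theta_i=1,\qquad\theta_i^{1/p}|A|_q\le\lambda_i\le|A|_q.\tag{5}$$
For $q<\infty$, use all nonzero singular values and take $\theta_i=(\lambda_i/|A|_q)^q$. For $q=\infty$ there is one term, with $e_1$ a top unit eigenvector maximizing $\langle He,Ae\rangle$. We only use pointwise bounds that are independent of these choices.

**Lemma 4.** *For compactly supported $X\in W^{1,p}(\Omega;\mathbb R^n)$ and $\zeta\in W^{1,p}(\Omega;\mathbb R^m)$,*
$$\int_\Omega \big(F'(Du_p;D\zeta-Du_p\,DX)+f_p\operatorname{div}X\big)\ge0.\tag{6}$$

*Proof.* For smooth $X,\zeta$ and small $\delta>0$, the competitor $(u_p+\delta\zeta)\circ(\mathrm{id}+\delta X)^{-1}$ has energy
$$\int_\Omega F\big((Du_p+\delta D\zeta)(I+\delta DX)^{-1}\big)\det(I+\delta DX).$$
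Differentiating at $\delta=0^+$ by dominated convergence gives (6).

We have $|F'(A;H)-F'(A;H')|\le C_p|A|^{p-1}|H-H'|$. Also $f_p\in L^\gamma_{\rm loc}$, and the exponent conjugate to $\gamma$ is $2n\le p$. So the general case follows by mollification. ∎

## 3. The limiting inequality

**Proposition 5.** *Let $x_0\in\Omega$, and let $\Phi(x,y)$ be smooth near $z_0=(x_0,u(x_0))$. Suppose that $\Lambda(x)e^{\Phi(x,u(x))}$ has a local maximum at $x_0$, and that $t=\Lambda(x_0)>0$. Then there is $\nu=(e,\xi)\in\mathbb R^n\times\mathbb R^m$ with $|e|=1$ and $|\xi|=t$ such that, at $z_0$,*
$$D\Phi\,\nu=0,\qquad D^2\Phi(\nu,\nu)\le|\Phi_x|^2+t|\Phi_x||\Phi_y|.\tag{7}$$

*Proof.* Rescale the target so that $t=1$, and assume $\Phi(z_0)=0$. Subtracting $|x-x_0|^4$ makes the maximum strict. After a cutoff, $\Phi$ is smooth with compact support. For $R>0$ put
$$H_R=\min\big\{D^2\Phi(z_0)(\nu,\nu)+R\,(D\Phi(z_0)\nu)^2:\ \nu=(e,\xi),\ |e|=|\xi|=1\big\}.$$
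It suffices to bound every $H_R$ by the right side of (7). Any limit of minimizing vectors as $R\to\infty$ then satisfies (7).

Fix $R$ and a number $K\ge1$. Constants $C$ may depend on these, but not on $p$. Put $\varphi=\Phi(\cdot,u)$ and $\varphi_p=\Phi(\cdot,u_p)$. Choose a ball $B$ centred at $x_0$ with $\overline{2B}\subset\Omega$. Take it so small that, on $\overline{2B}$, we have $|\varphi|<1/(4K)$ and $x_0$ is the only maximum point of $\Lambda e^\varphi$. Throughout, $p$ is large.

**Step 1: the measures.** The function
$$\tau\mapsto\int_Bf_p\exp\Big(p\varphi_p-\frac{pK}2(\varphi_p-\tau)^2\Big)dx$$
is smooth and positive, and tends to $0$ as $|\tau|\to\infty$. Let $Z_p$ be its maximum, attained at $\tau_p$. Define
$$\Theta=\Phi-\tfrac K2(\Phi-\tau_p)^2,\qquad \rho=Z_p^{-1}f_p\,e^{p\Theta(x,u_p(x))},\qquad d\mu_p=\mathbf 1_B\,\rho\,dx .$$
Then $\mu_p$ is a probability measure. The first and second derivative tests at $\tau_p$ give
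$$\tau_p=\int\varphi_p\,d\mu_p,\qquad\int(\varphi_p-\tau_p)^2d\mu_p\le\frac1{pK}.\tag{8}$$
In particular, $K|\varphi_p-\tau_p|\le1/2$ on $2B$.

The number $Z_p$ lies between the value of the function at $\tau=0$ and $\int_Bf_pe^{p\varphi_p}$. By (3), $Z_p^{1/p}\to1$. By (3) and strictness of the maximum, $\int_{2B\setminus O}\rho\to0$ for each open $O\ni x_0$. Therefore
$$\mu_p\rightharpoonup\delta_{x_0},\qquad\tau_p\to0,\qquad t_p:=Z_p^{1/p}e^{-\tau_p}\to1,\qquad\int_{2B}\rho\le2 .$$

**Step 2: concentration of the singular values.** By the uniform $C^{0,1/2}$ bound, $p\Theta(x,u_p(x))$ has bounded oscillation on balls of radius $6p^{-2}$ centred in $B$. Cover $B$ by $Cp^{2n}$ balls of radius $p^{-2}$ and apply Lemma 3 on each. This gives
$$\int_B\rho^\gamma\le Cp^{(2n+1)\gamma}.$$
Fix $\beta\in(0,\gamma-1)$ with $\beta(2n+1)\gamma/(\gamma-1)\le1/2$. Hölder's inequality yields
$$\int(\rho^\beta+\rho^{-\beta})\,d\mu_p\le\Big(\int_B\rho^\gamma\Big)^{\beta/(\gamma-1)}+|B|^\beta\le Cp^{1/2}.\tag{9}$$

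At a point of $B$ where $A=Du_p\neq0$, take any $\theta_i,\lambda_i$ satisfying (5). Put
$$\delta_i=|\lambda_i-t_p^2/\lambda_i|=2t_p\,|\sinh\log(\lambda_i/t_p)|\ \ge\ |\lambda_i-t_p|.$$
Since $|A|_q=t_p\rho^{1/p}e^{\tau_p-\Theta}$, we have
$$|\log(\lambda_i/t_p)|\le\tfrac1p|\log\theta_i|+\tfrac1p|\log\rho|+2|\varphi_p-\tau_p|.$$
We use $\sinh^2(a+b+c)\le\sinh^23a+\sinh^23b+\sinh^23c$. For $s>0$ and $p\ge6/\beta$, convexity of $\sinh$ on $[0,\infty)$ also gives
$$\sinh^2\big(\tfrac3p\log s\big)\le9(\beta p)^{-2}(s^\beta+s^{-\beta}).$$
As $\theta_i^{1\pm\beta}\le1$, we obtain
$$\sum_i\theta_i\delta_i^2\le\varepsilon_p(x):=Cp^{-2}(\rho^\beta+\rho^{-\beta})+C_0(\varphi_p-\tau_p)^2,\tag{10}$$
where $C_0$ is an absolute constant. The same computation gives $(|A|_q-t_p)^2\le\varepsilon_p$. By (8) and (9),
$$\limsup_{p\to\infty}\ p\int\varepsilon_p\,d\mu_p\le C_0/K.\tag{11}$$

**Step 3: the variation.** From now on, evaluate $\Theta$, $\Phi$ and their derivatives at $z=(x,u_p(x))$. Write $a=\Theta_x$ and $b=\Theta_y$. Take $\chi\in C_c^\infty(B;[0,1])$ with $\chi=1$ near $x_0$. Apply (6) to
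$$X=\frac{\chi e^{p\Theta}}{pZ_p}\,a,\qquad\zeta=-t_p^2\,\frac{\chi e^{p\Theta}}{pZ_p}\,b .$$
Use (4) with $H=D\zeta-A\,DX$, and set
$$\nu_i=(e_i,Ae_i),\qquad\tilde\nu_i=(e_i,\,t_p^2\lambda_i^{-2}Ae_i),\qquad\text{so that }|\nu_i-\tilde\nu_i|=\delta_i .$$
Since $A^TAe_i=\lambda_i^2e_i$, the chain rule gives
$$F'(A;H)=-\rho\sum_i\theta_i\big[\chi\,T_i+(\partial_{e_i}\chi)\,D\Theta\,\tilde\nu_i\big],$$
where
$$T_i=p\,(D\Theta\,\nu_i)(D\Theta\,\tilde\nu_i)+D^2\Theta(\nu_i,\tilde\nu_i).$$
It also gives
$$f_p\operatorname{div}X=\rho\,\big[\chi\,a\cdot(a+A^Tb)+O\big((1+|A|)/p\big)\big].$$

**Step 4: the limit.** Put $k=1-K(\varphi_p-\tau_p)\in[\frac12,\frac32]$. Then $D\Theta=kD\Phi$ and $D^2\Theta=kD^2\Phi-K\,D\Phi\otimes D\Phi$. Moreover,
$$(D\Theta\,\nu_i)(D\Theta\,\tilde\nu_i)\ge\tfrac12(D\Theta\,\nu_i)^2-\tfrac12|b|^2\delta_i^2 .$$
So for $p\ge8(K+R)$,
$$T_i\ge R(D\Phi\,\nu_i)^2+kD^2\Phi(\nu_i,\nu_i)-C_1p\,\delta_i^2-C(\delta_i+\delta_i^2),$$
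where $C_1=\frac98\sup|\Phi_y|^2$ does not depend on $K$.

In the first two terms, replace $\nu_i$ by $(e_i,Ae_i/\lambda_i)$, $z$ by $z_0$, and $k$ by $1$. Using (10), we get
$$\sum_i\theta_iT_i\ge H_R-C_1p\,\varepsilon_p-C\big(|z-z_0|+|k-1|+|t_p-1|+\sqrt{\varepsilon_p}+\varepsilon_p\big).$$
The last bracket tends to $0$ in $L^1(\mu_p)$, by Step 1 and (11).

The terms containing $\partial_{e_i}\chi$ contribute at most $C\int_{\{\nabla\chi\neq0\}}(1+\sqrt{\varepsilon_p})\,d\mu_p$, which tends to $0$. Finally, $|A|\le t_p+\sqrt{\varepsilon_p}$, and the bounded functions $a,b$ converge in $\mu_p$-measure to $\Phi_x(z_0),\Phi_y(z_0)$. Thus (6) and (11) give
$$H_R\le|\Phi_x(z_0)|^2+|\Phi_x(z_0)||\Phi_y(z_0)|+C_0C_1/K .$$
Let $K\to\infty$. ∎

## 4. A rigidity lemma

The next lemma concerns sets on which a 1-Lipschitz map is isometric. Facts (i)–(iii) in its proof are familiar from work on stretch loci and leaves [6, 10].

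**Lemma 6.** *Let $V\subset\mathbb R^n$ be open. Let $u,v:\mathbb R^n\to\mathbb R^m$ be continuous and equal outside $V$. Suppose that in $V$ the map $u$ is locally 1-Lipschitz and $v$ is locally $s$-Lipschitz, with $s<1$.*

*Let $S$ be a relatively closed subset of $V$ on which $w=u-v$ is bounded. Suppose that each $x\in S$ is, for all small $r>0$, a convex combination of points of $S\cap\partial B(x,r)$ whose mutual distances are preserved by $u$. Then $S=\emptyset$.*

*Proof.* Put $\Delta(a,b)=|a-b|^2-|u(a)-u(b)|^2$. Two facts hold inside any convex set on which $u$ is 1-Lipschitz.

(i) *If $\Delta=0$ on $A\times A$, then $u$ is an affine isometry on $\operatorname{conv}A$.* Indeed, for a convex combination $x=\sum\alpha_ia_i$,
$$0\le\sum\alpha_i\Delta(x,a_i)=-\Big|u(x)-\sum\alpha_iu(a_i)\Big|^2 .$$

(ii) *If $u$ is an affine isometry on a convex set $A$, and $\Delta(\cdot,c)$ vanishes at a relative interior point of $A$, then it vanishes on $A$.* Indeed, $\Delta(\cdot,c)$ is affine and nonnegative on $A$.

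For $x\in V$, let $E(x)$ be the set of vectors $e$ such that $u$ is isometric on $[x-\epsilon e,x+\epsilon e]$ for some $\epsilon>0$. Adjoin directions one at a time, using (ii) and (i). This shows that $E(x)$ is a linear subspace, and that $u$ is an affine isometry near $x$ in $x+E(x)$. Applying (ii) and (i) in a thin convex neighbourhood of a segment also gives:

(iii) *If $[x,c]\subset V$ and $\Delta(x,c)=0$, then $E(x)\subset E(x')$ for all $x'\in[x,c)$.*

Suppose $S\ne\emptyset$. Choose $x_0\in S$ minimizing $\dim E(x_0)$, and put $E=E(x_0)$ and $\Pi=x_0+E$. Let $T$ be the affine isometry on $\Pi$ that agrees with $u$ near $x_0$. Let $P$ be the component containing $x_0$ of the relative interior in $\Pi$ of $\{x\in\Pi\cap V:u(x)=T(x)\}$. Fact (i) gives:

(iv) *If $C\subset V$ is open and convex, $b\in P\cap C$ and $a\in\overline P\cap\overline C$, then $(a,b]\subset P$.*

**The set $S\cap P$ is relatively closed in $V$.** By (iii), $E(\cdot)$ is locally constant on $P$, so it equals $E$ there. Let $a\in S\cap\overline P$, and take $b\in P$ close to $a$. By (iv) and (iii), $E(a)\subset E$. Minimality of the dimension gives $E(a)=E$. Thus $u$ is affine near $a$ in $\Pi$, and agrees there with $T$ on a nonempty open set. Hence $a\in P$.

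**There is $o\in\overline P$ such that $\overline P\setminus V\subset\{o\}$ and $(o,x]\subset P$ for all $x\in P$.** We distinguish two cases.

First suppose that there are $o\notin V$ and $b\in P$ with $(o,b]\subset P$. Let $P'=\{x\in P:(o,x]\subset P\}$. As $w(o)=0$, we have $|w(x)|\ge(1-s)|x-o|$ on $P'$, hence on $\overline{P'}$. The map $w$ is 2-Lipschitz and vanishes outside $V$. So with $c=(1-s)/2$,
$$B(x,c|x-o|)\subset V\qquad\text{for all }x\in\overline{P'} .$$
For $x\in P\cap\overline{P'}$, the union of these balls along $(o,x]$ is an open convex subset of $V$ whose closure contains $o$. By (iv), all points of $P$ near $x$ lie in $P'$. Hence $P'$ is open and closed in $P$. So $P'=P$, and the assertion follows.

Otherwise, take $o=x_0$ and the relatively open set $P'=\{x\in P:[x_0,x]\subset P\}$. If $x\in\overline{P'}$, then $[x_0,x]\subset\overline P$. If this segment first left $V$ at a point $o'$, then (iv) would give $[x_0,o')\subset P$, which is the first case. So $[x_0,x]\subset V$, and (iv) gives $[x_0,x)\subset P$. Again $P'=P$, and now $\overline P\subset V$.

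**Conclusion.** On $P$ we have $|w(x)-w(o)|\ge(1-s)|x-o|$. So $S\cap P$ is bounded, and $(S\cap P)\cup\{o\}$ is compact. Hence some $x\in S\cap P$ maximizes $|x-o|$.

Write $x=\sum\alpha_ix_i$ as in the hypothesis, with all $\alpha_i>0$ and $r$ small. Then $x$ is a relative interior point of $\operatorname{conv}\{x_i\}$. By (i), $x_i-x\in E(x)=E$, so $x_i\in S\cap P$. But $\sum\alpha_i|x_i-o|^2=|x-o|^2+r^2$, contradicting maximality. ∎

## 5. Proof of Theorem 1

Let $V,v$ be as in (a), with $s=\|Dv\|_{L^\infty(V)}<\infty$. We prove
$$\sup_V\Lambda\le s.\tag{12}$$
By (2), this implies (a). Suppose (12) fails, and rescale the target so that $\sup_V\Lambda=1>s$. Extend $v$ by $u$ outside $V$. Put $w=u-v$ and $d=\operatorname{dist}(\cdot,\mathbb R^n\setminus V)$. Then $w$ is 2-Lipschitz and $|w|\le2d$.

**Blow-up.** For each integer $j\ge1$, the upper semicontinuous function $\Lambda d^{1/j}$ attains its maximum over $V$ at some point $x_j$. Since $d$ is bounded, $\Lambda(x_j)\to1$. With $r_j=d(x_j)$, define
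$$u_j(x)=\frac{u(x_j+r_jx)-u(x_j)}{r_j},\qquad w_j(x)=\frac{w(x_j+r_jx)}{r_j},$$
$$d_j(x)=\frac{d(x_j+r_jx)}{r_j},\qquad\Lambda_j(x)=\Lambda(x_j+r_jx).$$
(In this section the index $j$ always refers to these rescalings.) Proposition 5 holds for $(u_j,\Lambda_j)$, because both sides of the inequality in (7) scale alike.

Along a subsequence, $u_j,w_j,d_j$ converge locally uniformly to $u_*,w_*,d_*$. In $V_*=\{d_*>0\}$, the map $u_*$ is locally 1-Lipschitz and $u_*-w_*$ is locally $s$-Lipschitz. Also $|w_*|\le2d_*$.

By the choice of $x_j$, the functions $G_j=(\Lambda_j/\Lambda_j(0))^j$ satisfy $G_j(0)=1$, and $G_j\le1/d_j$ where $d_j>0$. On $V_*$ define the upper semicontinuous function
$$G(x)=\limsup_{j\to\infty,\ x'\to x}G_j(x')\ \le\ 1/d_*(x),$$
and put $S=\{G\ge1\}$. This set is relatively closed in $V_*$ and contains $0$, and $|w_*|\le2$ on it. We verify the remaining hypothesis of Lemma 6, which will give a contradiction.

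Fix $\bar x\in S$ and a ball $B$ centred at $\bar x$ with $\overline B\subset V_*$.

**Claim.** *Let $\mathcal P(x,y)=|y|^2-\sigma|x|^2+l(x,y)$, with $\sigma<1$ and $l$ affine. Put $\psi=\mathcal P(\cdot,u_*)$. Then $\psi(x')\ge\psi(\bar x)$ for some $x'\in S\cap\partial B$.*

Suppose not, and normalize $\psi(\bar x)=0$. By compactness there is $\eta>0$ such that every point of $\partial B$ satisfies $G<e^{-2\eta}$ or $\psi<-2\eta$. Let $h(\tau)=\eta(1-e^{-N\tau})$, so that $h<\eta$, $h(0)=0$ and $h'>0$. For a large fixed $N$,
$$Ge^{h(\psi)}\le e^{-\eta}\ \text{ on }\partial B,\qquad Ge^{h(\psi)}\ge1\ \text{ at }\bar x .$$
So for infinitely many $j$, the function $G_je^{h(\mathcal P(\cdot,u_j))}$ attains its maximum over $\overline B$ at an interior point $x_j'$, and $G_j(x_j')\ge e^{-2\eta}$. In particular, $\Lambda_j(x_j')\to1$.

Apply Proposition 5 at $x_j'$ with $\Phi=j^{-1}h\circ\mathcal P$. The condition $D\Phi\,\nu=0$ removes the term containing $h''$, and (7) becomes
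$$\frac2j\,h'\big(\mathcal P(x_j',u_j(x_j'))\big)\,\big(\Lambda_j(x_j')^2-\sigma\big)\le\frac C{j^2}.$$
The argument of $h'$ is bounded, so this is false for large $j$. The claim follows.

Put $Q(x,y)=|y|^2-|x|^2$ and $\bar z=(\bar x,u_*(\bar x))$. Let $\Gamma$ be the graph of $u_*$ over $S\cap\partial B$, a nonempty compact set. The point $(\bar z,Q(\bar z))$ belongs to the closed convex set
$$\operatorname{conv}\{(z,Q(z)):z\in\Gamma\}+\{0\}\times(-\infty,0].$$
Otherwise, separation gives $c\ge0$ and a linear $l$ with $(cQ+l)(\bar z)>\max_\Gamma(cQ+l)$. This persists if we increase $c$ slightly and replace $Q$ by $|y|^2-\sigma|x|^2$ with $\sigma$ just below $1$. That contradicts the claim.

Thus $\bar z=\sum\alpha_iz_i$ with $z_i\in\Gamma$, $\alpha_i>0$ and $\sum\alpha_i=1$, and
$$0\le\sum_i\alpha_iQ(z_i)-Q(\bar z)=\tfrac12\sum_{i,k}\alpha_i\alpha_kQ(z_i-z_k).$$
Each term on the right is nonpositive, since $u_*$ is 1-Lipschitz on $\overline B$. So all of them vanish. This is the hypothesis of Lemma 6, which now contradicts $0\in S$. We have proved (12) and (a).

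**Proof of (b).** Take for $v$ a Kirszbraun extension of $u|_{\partial V}$. Then $\|Du\|_{L^\infty(V)}\le\operatorname{Lip}(u,\partial V)$. A segment joining two points of $V$ either lies in $V$, or can be cut at its first and last points on $\partial V$. Hence $\operatorname{Lip}(u,V)\le\operatorname{Lip}(u,\partial V)$. The reverse inequality follows by continuity.

**Proof of (c).** We may assume that $u$ is not constant on the ball. Normalize so that the ball is $B_1=B(0,1)$, $u(0)=0$ and $\sup_{B_1}|u|=1$. We may also assume $\Lambda(0)>0$.

Let $\psi(x,y)=1+|y|^2-2|x|^2$. Since $\psi(x,u(x))\le0$ on $\partial B_1$, the function $\Lambda(x)\psi(x,u(x))_+$ has a positive interior maximum on $\overline B_1$. Apply Proposition 5 there with $\Phi=\log\psi$. It gives
$$\frac{2t^2-4}{\psi}\le\frac{16+8t}{\psi^2}.$$
As $\psi\le2$, we get $t^2\psi\le12+4t$. Therefore
$$\operatorname{lip}u(0)\le\Lambda(0)\le t\psi\le\min(2t,\,4+12/t)\le8 .$$

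**Proof of (d).** Apply (12) on small balls with $v=u$. Together with (2), this gives $\Lambda=\operatorname{lip}u$. Now (3) gives (d) along the subsequence defining $\Lambda$. Such a subsequence can be extracted from every subsequence, so (d) follows. ∎

## 6. Proof of Theorem 2

It suffices to treat each component $\Omega$ of $H_1\setminus Y$ separately. With $L=\operatorname{Lip}(f,\partial\Omega)$, we construct an $L$-Lipschitz extension $u$ of $f|_{\partial\Omega}$ such that
$$\operatorname{Lip}(u,\partial V)=L\quad\text{for every nonempty open }V\subset\Omega.\tag{13}$$
Gluing these maps gives an extension of $f$ with the same constant. For open $V\subset H_1\setminus Y$ we have $\partial(V\cap\Omega)\subset\partial V$. So (13) gives (1), again by cutting segments at $\partial V$.

If $L=0$, use a constant. If $\dim H_1=1$, use affine interpolation. So assume $L=1$ and $\dim H_1\ge2$. Below, an *extension* is a 1-Lipschitz map $H_1\to H_2$ equal to $f$ on $\partial\Omega$. Define
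$$\sigma(x)=\sup_{y\in H_2}\ \inf_{a\in\partial\Omega}\big(|x-a|-|y-f(a)|\big),\qquad W_k=\{x:|x|<k,\ \sigma(x)>1/k\}.$$
The function $\sigma$ is 1-Lipschitz, and $0\le\sigma\le\operatorname{dist}(\cdot,\partial\Omega)$. Put $W=\{\sigma>0\}=\bigcup_kW_k$.

**Lemma 7.** *Let $u$ be an extension, and let $V\subset\Omega$ be nonempty and open with $\lambda=\operatorname{Lip}(u,\partial V)<1$. Then some open ball in $W$ meets both $V$ and $H_1\setminus\overline V$.*

*Proof.* Let $V'=\Omega\cap\operatorname{int}\overline V$. Then $\partial V'\subset\partial V$, so $V'\ne\Omega$. By connectedness, $\partial V'$ meets $\Omega$. Choose $c\in V'$ close to a point of $\Omega\cap\partial V'$. With $R=\operatorname{dist}(c,\partial V')$, we can ensure $B(c,3R)\subset\Omega$. By Kirszbraun's theorem and gluing, there is an extension $v$ that is $\lambda$-Lipschitz on $\overline{V'}\supset\overline B(c,R)$.

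Let $\theta=(1-\lambda)/3$. For $x=c+r\nu$ with $|\nu|=1$ and $0\le r\le R$, put $y=v(x+\theta^2R\nu)$. Given $a\in\partial\Omega$, let $e=(a-x)/|a-x|$, and note that $|a-x|\ge2R$.

If $\langle e,\nu\rangle\ge\theta$, then
$$|y-f(a)|\le|x+\theta^2R\nu-a|\le|x-a|-\theta^3R+\theta^4R/4 .$$
If $\langle e,\nu\rangle<\theta$, the point $x'=x+\theta Re$ lies within $\frac32\theta^2R$ of $\overline B(c,R)$. Projecting it onto this ball gives $|v(x')-v(x)|\le\lambda\theta R+\frac32\theta^2R$. Hence
$$|y-f(a)|\le\theta^2R+|v(x)-v(x')|+|x'-a|\le|x-a|-\theta^2R/2 .$$

So $\sigma\ge\theta^3R/2$ on $\overline B(c,R)$, and the ball $B(c,R+\theta^3R/2)$ lies in $W\cap\Omega$. It contains $c\in\overline V$. It also contains a point of $\partial V'$, which is not in $\operatorname{int}\overline V$. This ball has the required properties. ∎

**Lemma 8.** *For every extension $u$, every $k$ and every $\eta>0$, there is an extension $v$ with $\operatorname{Lip}(v,W_k)<1$ and $|v-u|\le\eta$ on $W_k$.*

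*Proof.* Assume $W_k\ne\emptyset$. On $H_1\oplus H_2$ let $Q(x,y)=|y|^2-|x|^2$, with associated bilinear form $[\cdot,\cdot]$. Write $\gamma_a=(a,f(a))$ for $a\in\partial\Omega$.

For each $x\in W_{k+1}$ choose $z_x=(x,y_x)$ such that $|y_x-f(a)|\le|x-a|-\frac1{k+1}$ for all $a$. The points $z_x$ form a bounded set. For some $c>0$ independent of $x$ and $a$,
$$Q(\gamma_a-z_x)\le-\frac{|x-a|}{k+1}\le-2c(1+|a|).$$
The function $\phi(z)=\sup_xQ(z-z_x)-Q(z)$ is convex and Lipschitz; compare Fitzpatrick [9]. A Moreau envelope $\tilde\phi$ of $\phi$ with small parameter is convex, has Lipschitz gradient, and satisfies $\phi-c\le\tilde\phi\le\phi$.

Put $\Psi=Q+\tilde\phi$, and define a Lipschitz field $N$ by $D\Psi(z)h=2[N(z),h]$. Convexity gives
$$2[N(z),z-z']\ge\Psi(z)-\Psi(z')+Q(z-z').$$
Let $z=(x,u(x))$ and $z'=(x',u(x'))$, with $x,x'\in W_{k+1}$. Then $\Psi(z)\ge-c$, so $\Psi(z)-\Psi(\gamma_a)\ge c(1+|a|)$. For small $\tau>0$, the map $T=\mathrm{id}-\tau N$ therefore satisfies
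$$Q(Tz-Tz')\le(1-2\tau)Q(z-z')+C\tau^2|x-x'|^2\le C\tau^2|x-x'|^2,$$
$$Q(Tz-\gamma_a)\le(1-\tau)Q(z-\gamma_a)-c\tau(1+|a|)+C\tau^2\le-\tfrac c2\tau(1+|a|).$$

On $W_{k+1}$, the first component of $x\mapsto T(x,u(x))$ differs from the identity by $O(\tau)$, both uniformly and in Lipschitz norm. So it is bi-Lipschitz. Since $W_{k+1}$ contains a uniform neighbourhood of $W_k$, the contraction principle shows that its image contains $W_k$.

The moved graph thus defines a map $\tilde v$ on $W_k$. For some $c'>0$ independent of $\tau$,
$$|\tilde v-u|\le C\tau,\qquad\operatorname{Lip}(\tilde v,W_k)\le1+C\tau^2,\qquad|\tilde v(x)-f(a)|\le|x-a|-c'\tau .$$
Take $v=(1-\tau^{3/2})\tilde v$ on $W_k$ and $v=f$ on $\partial\Omega$, with $\tau$ small. Extend by Kirszbraun's theorem. ∎

The next lemma is a folding construction in the spirit of [4, 15].

**Lemma 9.** *Let $I\subset H_1$ be a segment with length in $[1/k,k]$. Let $v:H_1\to H_2$ be 1-Lipschitz, and $\lambda$-Lipschitz on $I$ with $\lambda<1$. For an integer $N\ge1$ put $w=(1-\lambda)/(8kN)$. Let $R_I=I+[0,w]e$, where $e$ is a unit vector perpendicular to $I$.*

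*Then $R_I$ is a union of $2N$ trapezoids, and there is a 1-Lipschitz map $h_I:R_I\to H_2$, isometric on each trapezoid, with $|h_I-v|\le2(k/N+w)$.*

*Proof.* Divide $I$ into $N$ blocks of equal length $b$. Suppose the increment of $v$ on a block is $D$. Replace $v$ there by a unit-speed path along a line, moving forward by $(b+|D|)/2$ and backward by $(b-|D|)/2$. If $D=0$, use any line.

The two moves can be made in either order. Choose the orders successively so that consecutive unit directions $\tau,\tau'$ always satisfy $\langle\tau,\tau'\rangle\le0$. The resulting path has $2N$ edges, each of length at least $4w$. It agrees with $v$ at the block endpoints.

Identify the plane of $R_I$ with $\mathbb R^2$, with $I$ along $e_1$. Extend the first edge to an affine isometry of this plane into $H_2$, which is possible since $\dim H_2\ge2$. Suppose that the linear part for one edge is $A$, with $Ae_1=\tau$, and that the next direction is $\tau'$. Put
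$$\alpha=\frac{\langle Ae_2,\tau'\rangle}{1-\langle\tau,\tau'\rangle}\in[-1,1],\qquad\mu=\alpha e_1+e_2 .$$
Then $\langle A\mu,\tau'\rangle=\alpha=\langle\mu,e_1\rangle$. So $A'e_1=\tau'$ and $A'\mu=A\mu$ define a linear isometry $A'$.

Switch from $A$ to $A'$ across the line through the vertex with direction $\mu$. These lines are disjoint within $R_I$ and avoid its short sides. We obtain a continuous piecewise isometry on a convex set, hence a 1-Lipschitz map. The error bound holds because $h_I=v$ at the block endpoints. ∎

**A supply of segments.** There are countably many families of segments in $H_1$ with two properties. Within each family, the mutual distances have a positive lower bound. Taken over all families, the pairs of endpoints are dense in $H_1\times H_1$.

If $H_1$ is separable, use one-element families. Otherwise, let $\kappa$ be its density character, and enumerate a dense set of segments as $(I_\alpha)_{\alpha<\kappa}$. Recursively choose a unit vector $e_\alpha$ orthogonal to all points of $I_\beta$ for $\beta\le\alpha$, and to all $e_\beta$ for $\beta<\alpha$. This is possible because their closed span has density less than $\kappa$. For each integer $l\ge1$, the family $\{I_\alpha+e_\alpha/l\}_{\alpha<\kappa}$ is $1/l$-separated. These families have the required properties.

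List the families as $\mathcal S_1,\mathcal S_2,\dots$, each occurring infinitely often. Call $I\in\mathcal S_k$ *active at stage $k$* if its length lies in $[1/k,k]$ and its $1/k$-neighbourhood lies in $W_k$.

**The construction.** Start with any extension $u_0$ and with $\eta_1=1$. Given $u_{k-1}$ and $\eta_k$, Lemma 8 gives an extension $v$ with $\lambda=\operatorname{Lip}(v,W_k)<1$ and $|v-u_{k-1}|\le\eta_k$ on $W_k$.

Choose $0<\rho\le\eta_k$ so that the $3\rho$-neighbourhoods of the active segments are disjoint and lie in $W_k$. Apply Lemma 9 to all of them with one $N$, so large that $2(k/N+w)\le(1-\lambda)\rho$.

Let $U_I$ be the open $\rho$-neighbourhood of $R_I$. For $x\in R_I$ and $x'\in\partial U_I$,
$$|h_I(x)-v(x')|\le(1-\lambda)\rho+\lambda|x-x'|\le|x-x'| .$$
By Kirszbraun's theorem and gluing, there is an extension $u_k$ equal to $h_I$ on each $R_I$ and to $v$ outside $\bigcup U_I$. It satisfies $|u_k-v|\le3\rho$. Hence $|u_k-u_{k-1}|\le4\eta_k$ on $W_k$. Put
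$$\delta_k=\frac w{2N},\qquad\eta_{k+1}=\min(\eta_k/2,\ \delta_k/k).$$

The maps $u_k$ converge on $W\cup\partial\Omega$. Let $u$ be a 1-Lipschitz extension of the limit. Then
$$|u-u_k|\le8\delta_k/k\quad\text{on }W_k.\tag{14}$$

**Verification of (13).** Suppose $\operatorname{Lip}(u,\partial V)<1$ for some nonempty open $V\subset\Omega$. By Lemma 7 and density, one of our segments $I$ lies in $W$, with one endpoint in $V$ and the other outside $\overline V$.

This segment is active at infinitely many stages $k$. For large such $k$, one short side of $R_I$ lies in $V$ and the other lies outside $\overline V$. So each of the $2N+1$ segments $I+i\delta_ke$, for $0\le i\le2N$, contains a point of $\partial V$.

Two of these points, $x$ and $x'$, lie in the same trapezoid. Thus $|u_k(x)-u_k(x')|=|x-x'|\ge\delta_k$. By (14),
$$\operatorname{Lip}(u,\partial V)\ge1-16/k .$$
Letting $k\to\infty$ gives a contradiction. This proves (13) and Theorem 2. ∎
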